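\documentclass[1p]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathsf{1}}
\newcommand{\two}{\mathsf{2}}
\newcommand{\three}{\mathsf{3}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{frontmatter}
\title{Near collision orbits in every reduced free homotopy class\\
of the three body problem with zero angular momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every reduced free homotopy class of the planar Newtonian three body problem
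contains infinitely many collision free solutions which have zero angular momentum and are
periodic modulo rotation. The result holds at every negative energy, provided that two of the
masses are unequal and the third is large enough. Moeckel and Montgomery realized all classes
for nearly equal masses and small nonzero angular momentum, and left the case of zero angular
momentum open. Our solutions are zeros of a multiple shooting problem posed in two Levi-Civita
charts. Its limit is built from explicit Keplerian ejection-collision orbits, and the unwanted
part of the topology is cancelled by passing close to a brake orbit. The proof does not use a
computer.
\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec:intro}

This paper uses near collision orbits to answer a topological question about the planar three
body problem. We regularize two kinds of binary collision, each in its own Levi-Civita chart,
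and join the charts by multiple shooting inside a level set of the first integrals. This is the
strategy with which Capi\'nski, Kepley and Mireles James \cite{CKM} study collisions in the
circular restricted problem. Here it is applied to the unrestricted problem and to infinite
chains of orbit segments, and its hypotheses are checked by hand. Remark \ref{rem:relevance}
says what is borrowed and what is new.

Three bodies with masses $m_1,m_2,m_3$ and positions $q_1,q_2,q_3\in\C$ move under Newtonian
attraction, with center of mass at rest. The oriented similarity class of their triangle is the
\emph{shape}
\[
\zeta=\frac{q_3-q_1}{q_2-q_1}\in\C\setminus\{0,1\}.
\]
A solution is \emph{reduced periodic} if after some time it returns to its initial state up to a
rotation. If it is collision free, its shape then traces a loop. The free homotopy classes of
loops in $\C\setminus\{0,1\}$ are called \emph{reduced free homotopy classes}.

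The bodies are collinear when $\zeta$ is real. Label the intervals $(-\infty,0)$, $(1,\infty)$
and $(0,1)$ by the letters $\one$, $\two$ and $\three$, which name the body in the middle. A path
in $\C\setminus\{0,1\}$ with nonreal end points has a \emph{word} in the group
$\langle\one,\two,\three\mid\one^2=\two^2=\three^2=e\rangle$, obtained by making it transverse to
the real axis and listing its crossings. The word is unchanged by homotopies which keep the end
points nonreal. Concatenating paths multiplies their words, and reversing a path inverts its
word. The fundamental group, based in the upper half plane, is the group $\Gamma$ of words of
even length. It is free on $\one\two$ and $\one\three$.

We consider two questions.
\begin{itemize}
\item \textbf{Q1:} \textit{Does every reduced free homotopy class contain a reduced periodic
solution with zero angular momentum?}
\item \textbf{Q2:} \textit{Can a bounded solution with zero angular momentum follow an
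arbitrary infinite sequence of homotopy classes?}
\end{itemize}
Without the condition on the angular momentum, Q1 was asked by Wu-Yi Hsiang in 1996. Montgomery
describes in \cite{MontBlow} his long effort to settle it at zero angular momentum. That case is
stated as open in \cite{MM}, and to our knowledge it has not been settled for any choice of
masses. We answer both questions for an open set of masses. Write
\begin{equation}\label{eq:masses}
m_1=1,\qquad m_2=\mu\alpha,\qquad m_3=\mu\beta,\qquad \alpha+\beta=1 .
\end{equation}

\begin{theorem}\label{thm:main1}
For every $\alpha_0\in(\frac12,1)$ there is $\mu_0>0$ with the following property. Let
$0<\mu<\mu_0$ and $|\alpha-\alpha_0|<\mu_0$, and fix any negative energy. Then every reduced free
homotopy class contains infinitely many geometrically distinct, collision free, reduced periodic
solutions with this energy and with zero angular momentum.
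\end{theorem}

\begin{theorem}\label{thm:main2}
Take masses and energy as in Theorem \ref{thm:main1}, and let $(g_k)_{k\in\Z}$ be any sequence in
$\Gamma$. There are a bounded, collision free solution with this energy and zero angular
momentum, and increasing times $t_k\to\pm\infty$ (as $k\to\pm\infty$), such that
$\im\zeta(t_k)>0$ and the word of $\zeta|_{[t_k,t_{k+1}]}$ is $g_k$ for every $k$.
\end{theorem}

After relabelling and rescaling, the theorems apply to any $m_2\ne m_3$ once $m_1$ is large
enough. The threshold does not depend on the homotopy class.

\begin{remark}[Scope]
The solutions are periodic modulo rotation, as in \cite{MM}. We give no numerical value for
$\mu_0$. The condition $m_2\neq m_3$ is used in an essential way, and Q1 remains open for three
equal masses.
\end{remark}

\begin{remark}[The role of brake orbits]
For $\mu=0$ the two light bodies move on Kepler orbits. At zero angular momentum they turn in
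opposite directions, so that $\arg\zeta$ is monotone between their encounters. This produces long
words with no cancellation. We obtain cancellation from a \emph{brake orbit}, that is, a solution
on which all three bodies stop at the same instant. It then retraces its path. By shadowing a
brake orbit a solution undoes what it has just written, and so the available words form a group.
It is then enough to find two elements which generate $\Gamma$.
\end{remark}

We first review related work. Section \ref{sec:setup} contains an abstract shooting theorem, and
Section \ref{sec:reg} the two regularizations. In Section \ref{sec:limit} we construct the
ejection-collision orbits of the limit problem and verify the hypotheses of the shooting theorem.
Section \ref{sec:words} shows that the resulting solutions avoid collisions and computes their
words. The main theorems are proved in Section \ref{sec:proofs}. One local estimate is postponed
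to \ref{app:encounter}.

\section*{Literature review}

\subsection{Homotopy classes of periodic orbits}

Moore \cite{Moore} searched numerically for periodic orbits of a given braid type by minimizing
the action. Montgomery \cite{Mont98} proved that this succeeds for almost all classes when the
potential is a strong force, and in \cite{MontPants} he gave a detailed description of the
$1/r^2$ problem with equal masses and zero angular momentum. For the Newtonian potential,
collisions have finite action, and a minimizing sequence can leave its class. Symmetry overcomes
this in particular cases, the best known being the figure eight of Chenciner and Montgomery
\cite{CM}, which has zero angular momentum. Further classes at zero angular momentum have been
found numerically \cite{SD}. For more bodies see \cite{KKS}, and for a recent discussion see
\cite{Mont26}.

The closest earlier result is that of Moeckel and Montgomery \cite{MM}. For nearly equal masses
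and small \emph{nonzero} angular momentum they realize every reduced class, using Moeckel's
symbolic dynamics near triple collision \cite{Moeckel}. Their orbits pass from collapse to
expansion by a rapid spin of the triangle, a mechanism which is absent at zero angular momentum.

\subsection{Shadowing of collision chains}

Poincar\'e called solutions of the second species those which approach chains of Kepler arcs
joined at collisions as the small masses tend to zero. Chaotic sets of such solutions were
constructed in the circular restricted problem by Bolotin and MacKay \cite{BM} and by Font, Nunes
and Sim\'o \cite{FNS}. Bolotin and Negrini \cite{BN} treated periodic solutions of the
unrestricted problem, and Bolotin \cite{Bolotin} proved general shadowing theorems. The theorems
of \cite{Bolotin} concern arcs with nonconjugate end points along which the unperturbed
Hamiltonian is smooth. Some of our arcs have conjugate end points and the others hit the heavy
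body, so we prove the shadowing statement that we need.

\begin{remark}[Relation to earlier work]\label{rem:relevance}
From \cite{CKM} we take the formulation of collision orbits as nondegenerate zeros of a shooting
operator which passes through several Levi-Civita charts in a level set. We parameterize the
level set directly, and so need no unfolding parameter. The treatment of a close encounter as a
passage near a saddle, and the use of bounded sequences for chains, follow
\cite{BM,BN,Bolotin}. Long excursions as a source of hyperbolicity go back to Alekseev; see
\cite{Moser}. The cancellation of repeated letters is also central in \cite{MM}. The new
ingredients are the explicit chains of Section \ref{sec:limit}, the control in Section
\ref{sec:words} of the side on which each collision is passed, and the use of brake orbits to
invert words.
\end{remark}

\section{Problem setup}\label{sec:setup}

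Let $\mathcal A$ be a finite alphabet and let $\Sigma\subset\mathcal A^{\Z}$ be a closed, shift
invariant set of \emph{itineraries} $\bg=(\gamma_n)$. In the application a letter is an arc, and
a point
\[
\theta=(y,\varphi^-,\varphi^+)\in\R^2\times\R\times\R
\]
describes the encounter at which one arc ends and the next begins.

Suppose that each $\gamma\in\mathcal A$ has departure data $(y^+_\gamma,\varphi^+_\gamma)$ and
arrival data $(y^-_\gamma,\varphi^-_\gamma)$, and that $y^-_{\gamma_{n-1}}=y^+_{\gamma_n}$ along
every itinerary. The \emph{reference points}
\[
\theta^0_n=(y^+_{\gamma_n},\varphi^-_{\gamma_{n-1}},\varphi^+_{\gamma_n})
\]
take finitely many values. For $\mu\ge0$ small let $\Phi^\pm_{\gamma,\mu}$ be $C^1$ maps into
$\R^4$, defined on fixed neighborhoods of the relevant reference points. The shooting equations
for $\bg$ are
\begin{equation}\label{eq:shoot}
\Phi^+_{\gamma_n,\mu}(\theta_n)=\Phi^-_{\gamma_n,\mu}(\theta_{n+1}),\qquad n\in\Z .
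\end{equation}
We assume the following.
\begin{itemize}
\item[(H1)] $\Phi^\pm_{\gamma,\mu}\to\Phi^\pm_{\gamma,0}$ in $C^1$ as $\mu\to0$. The map
$\Phi^\pm_{\gamma,0}$ depends only on $(y,\varphi^\pm)$, and
$\Phi^+_{\gamma,0}(y^+_\gamma,\varphi^+_\gamma)=\Phi^-_{\gamma,0}(y^-_\gamma,\varphi^-_\gamma)$.
\item[(H2)] At these data, the solutions of the linear equation
$D\Phi^+_{\gamma,0}(\delta y,\delta\varphi^+)=D\Phi^-_{\gamma,0}(\delta y',\delta\varphi^-)$ form
a graph over $\delta y\in\R^2$. We write $\delta y'=M_\gamma\delta y$ on this graph.
\item[(H3)] There are invertible matrices $M_a,M_b$ such that $M_bM_a$ has no eigenvalue of
modulus one. Along each itinerary, $(M_{\gamma_n})$ is the alternating sequence
$\dots,M_a,M_b,M_a,\dots$ with at most three identity matrices inserted between consecutive terms.
\end{itemize}

\begin{theorem}\label{thm:shoot}
Assume (H1)--(H3). There is $r>0$ such that, for all small $\mu$ and all $\bg\in\Sigma$,
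Equation \eqref{eq:shoot} has exactly one solution with $\sup_n|\theta_n-\theta_n^0|\le r$. This
supremum tends to zero as $\mu\to0$, uniformly in $\bg$. For fixed $\mu$, each $\theta_n$ is a
continuous function of $\bg$ in the product topology.
\end{theorem}

\begin{proof}
Write \eqref{eq:shoot} as $F_\mu(\theta)=0$ in $\ell^\infty(\Z,\R^4)$, and put
$L=DF_0(\theta^0)$. By (H2) the $n$-th component of the equation $L\,\delta\theta=f$ can be solved
for $(\delta\varphi^+_n,\delta y_{n+1},\delta\varphi^-_{n+1})$. This expresses the two angles in
terms of $\delta y_n$ and $f_n$, and leaves the recurrence
\[
\delta y_{n+1}=M_{\gamma_n}\delta y_n+e_n,\qquad |e_n|\le C|f_n| .
\]
Group its steps from one occurrence of $M_a$ to the next. By (H3) we obtain a recurrence with the
constant hyperbolic matrix $M_bM_a$ and with forcing bounded by $C\|f\|$. It has a unique bounded
solution, of size at most $C\|f\|$. Hence $\|L^{-1}\|\le C$ for all itineraries.

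Only finitely many maps occur in $F_\mu$. By (H1) we can therefore choose $r$ so that
$\|\mathrm{Id}-L^{-1}DF_\mu\|\le\frac12$ on the closed ball of radius $r$ about $\theta^0$, for
all small $\mu$. Moreover $\|L^{-1}F_\mu(\theta^0)\|\to0$ uniformly in $\bg$. So
$\theta\mapsto\theta-L^{-1}F_\mu(\theta)$ is a contraction of the ball, and its fixed point lies
within $2\|L^{-1}F_\mu(\theta^0)\|$ of $\theta^0$.

If a sequence of itineraries converges to $\bg$, then every componentwise limit point of the
corresponding solutions solves \eqref{eq:shoot} for $\bg$ and lies in the closed ball. Continuity
follows from uniqueness and compactness.
\end{proof}

\section{Regularization of collisions in the three body problem}\label{sec:reg}

Take the masses \eqref{eq:masses} with $\alpha>\beta>0$. We call bodies 1, 2 and 3 the Sun, the
inner planet and the outer planet. All negative energies are equivalent by scaling, and we fix
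the energy $-\mu\alpha/2$. The angular momentum is zero throughout. For $p,q\in\C$ we write
$p\times q=\im(\bar pq)$, and we put $d_{ik}=|q_i-q_k|$.

\subsection{Regularization of collisions with the Sun}\label{sec:regSun}

Let $\varepsilon=\mu\alpha/(1+\mu\alpha)$, and use the Jacobi coordinates $X=q_2-q_1$ and
$Y=q_3-q_1-\varepsilon X$. Then
\begin{align*}
\ddot X&=-(1+\mu\alpha)\frac{X}{|X|^3}
+\mu\beta\Big(\frac{q_3-q_2}{d_{23}^3}-\frac{q_3-q_1}{d_{13}^3}\Big),\\
\ddot Y&=-(1+\mu)\Big((1-\varepsilon)\frac{q_3-q_1}{d_{13}^3}
+\varepsilon\frac{q_3-q_2}{d_{23}^3}\Big).
\end{align*}
For $\mu=0$ these are two Kepler problems, which we call the \emph{limit problem}. Its energies
$E$ (outer planet) and $\bar E$ (inner planet) satisfy
\begin{equation}\label{eq:energies}
\alpha\bar E+\beta E=-\alpha/2 .
\end{equation}
Put $G=Y\times\dot Y$. The vanishing of the angular momentum and the equation for $Y$ give
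\begin{equation}\label{eq:G}
X\times\dot X=-c_\mu G,\qquad
\dot G=(1+\mu)\varepsilon(1-\varepsilon)\,(Y\times X)\,(d_{23}^{-3}-d_{13}^{-3}),
\end{equation}
where $c_\mu>0$ is smooth in $\mu$ and $c_0=\beta/\alpha$.

Set $X=\xi^2$ and $dt=|X|\,d\tau$, and add the Kepler energy of $X$ as a variable. This is
Levi-Civita's regularization \cite{LC}. The resulting vector field is smooth in the state and in
$\mu\ge0$, also at $\xi=0$, as long as $d_{13}$ and $d_{23}$ do not vanish. We have
$X\times\dot X=2\im(\bar\xi\xi')$, so a collision with the Sun is possible only at an instant when
$G=0$.

We will need the dynamics near a collinear motion with $0\le X<Y$. Rotate each state so that
$Y>0$, and put $\mathbf y=(\im\xi,\im\xi')$. By \eqref{eq:G} the state is collinear exactly when
$\mathbf y=0$. The collinear states are invariant, so along any nearby solution
\begin{equation}\label{eq:transverse}
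\mathbf y'=\mathbf M\,\mathbf y,
\end{equation}
with a matrix $\mathbf M$ which depends continuously on the state and on $\mu$. On a collinear
motion of the limit problem, \eqref{eq:transverse} is the transverse variational equation.

This variational equation is easy to solve. For a radial Kepler motion $r(t)$, a transverse
variation has a constant angular momentum $\ell$ and a polar angle $\psi(t)$. Conservation of the
eccentricity vector says that $\psi+\ell\dot r$ is constant, and the constant does not change at
regularized collisions. Let $\hat G$ and $\vartheta$ be the variations of $G$ and of $\arg(Y/X)$.
By \eqref{eq:G},
\begin{equation}\label{eq:vartheta}
\hat G=\mathrm{const},\qquad
\vartheta+\hat G\Big(\dot Y+\frac\beta\alpha\dot X\Big)=\mathrm{const}.
\end{equation}
The variation is trivial if and only if both constants vanish.

\subsection{Regularization of collisions between the planets}\label{sec:regPlanets}

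Now put $x=q_3-q_2$ and $Z=\alpha q_2+\beta q_3-q_1$. Then
\begin{equation}\label{eq:x}
\ddot x=-\mu\frac{x}{|x|^3}+T(x,Z),\qquad
T=\frac{Z-\beta x}{|Z-\beta x|^3}-\frac{Z+\alpha x}{|Z+\alpha x|^3}=O(|x|),
\end{equation}
and $\ddot Z$ is a smooth function of $(x,Z,\mu)$ near $x=0$, $Z\ne0$. With
$h=\frac12|\dot x|^2-\mu/|x|$ and $g=x\times\dot x$, our level set is
\begin{equation}\label{eq:level}
\frac{|\dot Z|^2}{2(1+\mu)}+\alpha\beta h-\frac{\alpha}{|Z-\beta x|}-\frac{\beta}{|Z+\alpha x|}
=-\frac\alpha2,\qquad
\frac{Z\times\dot Z}{1+\mu}+\alpha\beta g=0 .
\end{equation}

An \emph{encounter} of the limit problem is a state with $x=0$. After a rotation $Z=\rho>0$. By
\eqref{eq:level}, $\dot Z=w$ is real and $\dot x=ue^{i\varphi}$, where $u=u(\rho,w)>0$ is given by
\begin{equation}\label{eq:u}
w^2+\alpha\beta u^2=2/\rho-\alpha .
\end{equation}
We call $y=(\rho,w)$ the \emph{vertex} and $\varphi$ the \emph{direction} of the encounter. The
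velocities of the planets are
\begin{equation}\label{eq:vel}
\dot X=w-\beta ue^{i\varphi},\qquad \dot Y=w+\alpha ue^{i\varphi}.
\end{equation}

For $\mu>0$ set $x=z^2$ and $dt=|z|^2d\tau$. Equation \eqref{eq:x} becomes
\begin{equation}\label{eq:LC}
z''=\tfrac12hz+\tfrac12|z|^2\bar z\,T,\qquad h'=2\re(\bar z\bar z'T),\qquad
2|z'|^2-h|z|^2=\mu ,
\end{equation}
where the left side of the last relation is a first integral. Put $\kappa=\sqrt{h/2}$ and define
$a,b\in\C$ by $z=a+b$, $z'=\kappa(b-a)$. The last relation then reads $-4h\re(a\bar b)=\mu$.

Let $\theta=(\rho,w,\varphi^-,\varphi^+)$. Suppose that the \emph{deflection}
$\chi=\varphi^+-\varphi^-$, taken modulo $2\pi$, satisfies $0<|\chi|<\pi$, and put
$\Theta=\chi+\pi\sgn\chi$. Consider the initial condition
\begin{equation}\label{eq:initial}
\begin{gathered}
Z=\rho,\qquad \re\dot Z=w,\qquad (a,b)=\sqrt\mu\,(\hat a,\hat b),\\
\hat b=\frac{e^{i\varphi^+/2}}{\sqrt{4h|\sin(\chi/2)|}},\qquad \hat a=e^{-i\Theta/2}\,\hat b .
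\end{gathered}
\end{equation}
It satisfies $-4h\re(a\bar b)=\mu$, because $\cos(\Theta/2)=-|\sin(\chi/2)|$. Here $x$ and $g$ are
$\mu$ times smooth functions of $(\theta,h)$. So \eqref{eq:level} determines $h=u^2/2+O(\mu)$ and
$\im\dot Z=O(\mu)$ as smooth functions of $(\theta,\mu)$. We call the solution with this initial
condition the \emph{passage} $\theta$.

Two properties can be read from \eqref{eq:initial}. First, at the initial point
\begin{equation}\label{eq:gsign}
g=4\kappa\im(\bar ab)\quad\text{has the sign of }\chi .
\end{equation}
Second, time reversal exchanges $a$ and $b$. It therefore maps the passage
$(\rho,w,\varphi^-,\varphi^+)$ to the passage $(\rho,-w,\varphi^++\pi,\varphi^-+\pi)$.

We parameterize the forward half and the backward half of a passage by
$\varsigma=\sqrt\mu\,\exp|\int_0^\tau\kappa\,d\tau|$.

\begin{lemma}\label{lem:encounter}
Let $\theta$ range over a compact set on which $u>0$ and $0<|\chi|<\pi$. For every small
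$\sigma_1>0$ and all small $\mu$, both halves are defined for
$\sqrt\mu\le\varsigma\le\sigma_1$ and have the following properties.
\begin{enumerate}
\item Fix $\sigma\in(0,\sigma_1]$. As $\mu\to0$, the state at $\varsigma=\sigma$ on the forward
half converges, in $C^1$ as a function of $\theta$. Its limit lies on the motion of the limit
problem which leaves the vertex $(\rho,w)$ with direction $\varphi^+$. The same holds for the
backward half and the motion which arrives with direction $\varphi^-$.
\item The ratios $|x|/\varsigma^2$ and $|dt/d\varsigma|/\varsigma$ are bounded above and below by
positive constants. In particular the planets do not collide.
\item Along the whole passage $Z=\rho+O(\sigma_1^2)$. A continuous branch of $\arg x$ starts at
$\varphi^+-\Theta$ and ends at $\varphi^+$, up to errors $O(\sigma_1^4+\mu/\sigma_1^2)$.
\end{enumerate}
\end{lemma}

The proof is in \ref{app:encounter}.

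\section{Ejection-collision orbits of the limit problem}\label{sec:limit}

In this section $\mu=0$ until Corollary \ref{cor:shadow}. An \emph{arc} is a motion which leaves
an encounter and arrives at another one, with no encounter in between. Collisions of the inner
planet with the Sun are regularized. By \eqref{eq:vel}, the energy of the outer planet at an
encounter is
\begin{equation}\label{eq:Ephi}
E=\frac{E^++E^-}{2}+\frac{E^+-E^-}{2}\cos\varphi,\qquad
E^\pm=\frac{(w\pm\alpha u)^2}{2}-\frac1\rho .
\end{equation}
Using \eqref{eq:u} we find
\[
E^+-E^-=2\alpha uw,\qquad
E^++E^-=\frac{\alpha-\beta}{\beta}\Big(\frac2\rho-w^2\Big)-\frac{\alpha^2}{\beta}.
\]
Both vanish at $w=0$, $\rho=\rho_0$, where
\[
\rho_0=\frac{2(\alpha-\beta)}{\alpha^2}=2\Big(1-\frac{\beta^2}{\alpha^2}\Big)\in(0,2).
\]
Since $\alpha\ne\beta$, the pair $(E^-,E^+)$ is a coordinate system for vertices near
$(\rho_0,0)$. In these coordinates $\rho$ is a symmetric function, its partial derivatives do not
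vanish, and $w$ has the sign of $E^+-E^-$.

Let $P(E)=2\pi(-2E)^{-3/2}$ be the Kepler period. With $\bar E$ given by \eqref{eq:energies},
the ratio of the periods of the two planets is
\[
N(E)=\frac{P(E)}{P(\bar E)}=\Big(-\frac1{2E}-\frac\beta\alpha\Big)^{3/2}.
\]
As $E\to0^-$ we have $N\to\infty$, $N'\to\infty$ and $N''/(N')^2\to0$.

\subsection{Radial arcs}

Leave a vertex near $(\rho_0,0)$ with direction $0$. The outer planet moves outwards with energy
$E=E^+$, which we assume to be negative, and the inner planet falls into the Sun. We ask that
they meet again at distance $\rho'$ with direction $\pi$, after one excursion of the outer planet
and $j$ collisions of the inner one. The time needed to fall from $\rho$ to the Sun is
$\omega(E,\rho)=\int_0^\rho(2E+2/r)^{-1/2}dr$. The two flight times are
\[
P(E)-\omega(E,\rho)-\omega(E,\rho')\quad\text{and}\quad
(j-1)P(\bar E)+\omega(\bar E,\rho)+\omega(\bar E,\rho').
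\]
So the conditions on the new vertex are that its coordinate $E^-$ equals $E$, and that
\begin{equation}\label{eq:timing}
N(E)=j-1+f(E,\rho)+f(E,\rho'),\qquad
f(E,\rho)=\frac{\omega(E,\rho)+\omega(\bar E,\rho)}{P(\bar E)} .
\end{equation}
The function $f$ is smooth near $(0,\rho_0)$, because $\rho_0<2$, and $\partial_\rho f>0$.

\begin{lemma}\label{lem:radial}
For every large even $j$ there are energies $E_a<E_b<0$ with the following properties. Let $v$
and $\bar v$ be the vertices with $(E^-,E^+)=(E_a,E_b)$ and $(E^-,E^+)=(E_b,E_a)$.
\begin{enumerate}
\item There is a collinear arc $R_a$ from $\bar v$ to $v$ with $j$ collisions with the Sun, and a
collinear arc $R_b$ from $v$ to $\bar v$ with $j+6$.
\item Both planets are at rest at the midpoint of each arc, and $X<Y$ in its interior.
\item As $j\to\infty$, we have $E_a,E_b\to0$ and $N(E_b)-N(E_a)\to6$.
\end{enumerate}
\end{lemma}

\begin{proof}
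The vertices $v$ and $\bar v$ have the same $\rho=\rho(E_a,E_b)$, so \eqref{eq:timing} reads
\[
N(E_a)=j-1+2f(E_a,\rho),\qquad N(E_b)=j+5+2f(E_b,\rho).
\]
Take $N(E_a)$ and $N(E_b)$ as unknowns. Since $dE/dN\to0$, for large $j$ the right side is a
contraction of the unit ball about $(j-1,j+5)+2f(0,\rho_0)(1,1)$. This gives the energies and
part 3.

Each motion is symmetric in time about its midpoint. The number of collisions is even, so both
planets are then at apocenter. During the first half the outer planet moves outwards. At a first
meeting in that half the inner planet would have to move outwards at least as fast, which is
impossible since $\bar E<E$. The second half follows by symmetry.
\end{proof}

Let $\vartheta_{\rm dep}$ and $\vartheta_{\rm arr}$ be the values of a transverse variation at
departure and arrival on one of these arcs. If the arc leaves $(\rho,w)$, it arrives at
$(\rho,-w)$. By \eqref{eq:vartheta} and \eqref{eq:vel},
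\begin{equation}\label{eq:twist}
\vartheta_{\rm arr}-\vartheta_{\rm dep}=\frac2\alpha\big((\alpha-\beta)u+w\big)\,\hat G .
\end{equation}
The coefficient of $\hat G$ is positive for large $j$, because then $w$ is small.

\subsection{Resonant arcs}

For large $j$ choose an integer $K$ such that $K$, $K+1$ and $K+2$ lie in
$[N(E_a)+1,N(E_b)-1]$. Let $k$ be one of these three integers. By \eqref{eq:Ephi} there is a
unique $\varphi_k\in(0,\pi)$ for which leaving $v$ with direction $\pm\varphi_k$ gives $N(E)=k$.
We have
\[
\varphi_K>\varphi_{K+1}>\varphi_{K+2}.
\]
Moreover $|\cos\varphi_k|\le\frac34$ for large $j$, because $N$ is asymptotically affine on
$[E_a,E_b]$. At $\bar v$ the corresponding directions are $\pm(\pi-\varphi_k)$.

With such initial data the planets move on ellipses in opposite senses. They return together to
their initial state after one revolution of the outer planet and $k$ of the inner planet. We call
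this motion the \emph{resonant arc} of index $k$ and sign $\pm$, at $v$ or at $\bar v$. Time
reversal preserves the index, changes the sign, and exchanges $v$ and $\bar v$.

\begin{lemma}\label{lem:resonant}
For large $j$, a resonant arc has no collision in its interior. With short pieces at its ends
removed, its shape curve has the word
\[
c_k=\one(\two\one)^k .
\]
If the sign is $+$, the curve starts in the upper half plane.
\end{lemma}

\begin{proof}
By time reversal we may assume that the sign is $+$. Then $G>0$, and $G$ is bounded above and
below uniformly in $j$. The argument of $\zeta=Y/X$ increases strictly from $0$ to $2\pi(k+1)$.
It remains to show that $|\zeta|>1$ whenever $\arg\zeta$ is a multiple of $2\pi$ in the interior.

Let $r_X(\psi)$ and $r_Y(\psi)$ be the polar equations of the ellipses, with the encounter at
$\psi=0$. A Kepler ellipse with angular momentum $\ell$ has $1/r$ equal to $\ell^{-2}$ plus a
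first harmonic in $\psi$, and $d(1/r)/d\psi=-\dot r/\ell$. Hence
\[
\frac1{r_X}-\frac1{r_Y}=\frac{\alpha^2-\beta^2}{\beta^2G^2}(1-\cos\psi)+\frac{w}{\beta G}\sin\psi .
\]
So $r_Y>r_X$ except on an interval of angles of length $O(|w|)$ which has $0$ as an end point.
The outer planet crosses this interval in time $O(|w|)$, at the start or at the end of the arc.
During that time both planets are close to the point of encounter, so $\arg\zeta$ differs from its
initial or final value by less than $2\pi$. Since $w\to0$ as $j\to\infty$, the claim follows.
\end{proof}

\subsection{The shooting operator}

Our alphabet consists of $R_a$, $R_b$ and the twelve resonant arcs.

\begin{definition}
A \emph{cluster} is a string of resonant arcs at one vertex and with one sign. Its indices are
$(K)$, $(K,K+1,K)$ or $(K,K+2,K)$, and we say that it has type $0$, $1$ or $2$ respectively. The
set $\Sigma$ consists of all itineraries of the form
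\[
\dots,\ R_a,\ \text{cluster at }v,\ R_b,\ \text{cluster at }\bar v,\ R_a,\ \dots
\]
\end{definition}

In such an itinerary every deflection satisfies $0<|\chi|<\pi$. The set $\Sigma$ is closed, and it
is invariant under time reversal.

On each arc $\gamma$ the outer planet passes its apocenter once, and $X\ne0$ at that instant. Near
this state take the section $Y\cdot\dot Y=0$ in our level set, modulo rotation. For small
$\mu\ge0$, the values of $(X,\dot X)$ in the frame $Y>0$ are coordinates on the section. Indeed,
\eqref{eq:G} gives $G$, and the energy then gives $|Y|$.

Define $\Phi^+_{\gamma,\mu}(\theta)$ by following the passage $\theta$ forward to
$\varsigma=\sigma_1$, and then following the regularized flow of Section \ref{sec:regSun} along
$\gamma$ to the section. Define $\Phi^-_{\gamma,\mu}(\theta)$ in the same way in backward time.
For $\mu=0$ use the motions of the limit problem which leave or reach the vertex. Hypothesis (H1)
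follows from part 1 of Lemma \ref{lem:encounter} and the smoothness of the regularized flow.

\begin{lemma}\label{lem:nondeg}
For large $j$, hypotheses (H2) and (H3) hold.
\end{lemma}

\begin{proof}
A solution of the linear equation in (H2) is an infinitesimal variation of the arc, within the
level set, which still begins and ends at an encounter.

\emph{Resonant arcs.} Let the duration vary by $\delta t$. Kepler ellipses are closed. So, to
first order, the final state of the outer planet is its varied initial state advanced by the time
$\delta t-P'(E)\delta E$. For the inner planet this time is $\delta t-kP'(\bar E)\delta\bar E$.
The planets meet again if and only if
\[
\big(\delta t-P'(E)\delta E\big)\dot Y=\big(\delta t-kP'(\bar E)\delta\bar E\big)\dot X .
\]
Since $\dot X\times\dot Y=uw\sin\varphi\ne0$, both coefficients vanish. As $P'>0$ and
$\alpha\,\delta\bar E+\beta\,\delta E=0$, this means that $\delta E=\delta\bar E=\delta t=0$. The
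final variation then equals the initial one. By \eqref{eq:Ephi}, the condition $\delta E=0$
determines $\delta\varphi^+$ from $\delta y$. So (H2) holds with $M_\gamma=\mathrm{Id}$.

\emph{Radial arcs.} By reflection symmetry the equation splits into a transverse part, in the
variables $\delta\varphi^\pm$, and a collinear part. In the transverse part
$\vartheta_{\rm dep}=\vartheta_{\rm arr}=0$, so $\hat G=0$ by \eqref{eq:twist}. Since
$G=\rho\alpha u\sin\varphi$ at an encounter, $\delta\varphi^+=\delta\varphi^-=0$.

For the collinear part, let $(E_{-1},E_0)$ and $(E_0,E_1)$ be the coordinates of the two
vertices. Linearizing \eqref{eq:timing} gives
\begin{equation}\label{eq:recurrence}
N'(E_0)\,\delta E_0=p_{-1}\delta E_{-1}+p_0\,\delta E_0+p_1\delta E_1 .
\end{equation}
The coefficients $p_i$ are bounded uniformly in $j$. Also $p_{\pm1}\ne0$, because
$\partial_\rho f$ and the partial derivatives of $\rho$ do not vanish. So (H2) holds with
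invertible matrices $M_a$ and $M_b$.

An eigenvalue of $M_bM_a$ of modulus one would give a nonzero bounded sequence $(\delta E_n)$ which
satisfies \eqref{eq:recurrence} at every step. Taking the supremum over $n$ shows that this is
impossible once $N'(E_a)$ and $N'(E_b)$ are large.
\end{proof}

We now fix $j$ and $K$, and then a small $\sigma_1$. Theorem \ref{thm:shoot} gives the following.

\begin{corollary}\label{cor:shadow}
For small $\mu>0$, each $\bg\in\Sigma$ determines a regularized solution $O(\bg)$ with energy
$-\mu\alpha/2$ and zero angular momentum, up to rotation and time shift. It consists of passages
joined by segments which converge to the arcs $\gamma_n$ as $\mu\to0$, uniformly in $\bg$ and $n$.
For fixed $\mu$, each passage and each segment depends continuously on $\bg$. Periodic itineraries
give reduced periodic solutions, and the reversed itinerary gives the time reversed solution.
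\end{corollary}

The last sentence follows from uniqueness, together with the behavior of passages under time
reversal.

\section{Passing the collisions, and symmetric orbits}\label{sec:words}

The solution $O(\bg)$ can have a collision only on a radial segment, and only between the Sun and
the inner planet. We now exclude this for suitable itineraries, and compute words.

\subsection{Clusters}

\begin{lemma}\label{lem:cluster}
For small $\mu$, the part of $O(\bg)$ which follows a cluster is collision free. For a cluster at
$v$ of sign $+$ and type $i$, its word is $u_i$, where
\[
u_0=c_K,\qquad u_i=c_K\,\three\,c_{K+i}\,\two\,c_K\quad(i=1,2).
\]
\end{lemma}

\begin{proof}
The resonant segments are covered by Lemma \ref{lem:resonant}. During a passage,
$\zeta-1=x/(Z-\beta x)$ stays in a small punctured disc, and part 3 of Lemma \ref{lem:encounter}
describes its argument. Here $\varphi^\pm\in(0,\pi)$. If the index increases, then $\chi<0$, and
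the argument goes from about $\varphi^-+\pi$ down to about $\varphi^+$. The word is $\three$. If
the index decreases, then $\chi>0$, and the argument goes from about $\varphi^--\pi$ up to about
$\varphi^+$. The word is $\two$.
\end{proof}

\subsection{Radial segments}

By a \emph{radial piece} we mean a radial segment together with the passages at its two ends. Let
$\chi_{\rm dep}$ and $\chi_{\rm arr}$ be the deflections of these passages. The next lemma shows
that they control the small displacement from the line.

\begin{lemma}\label{lem:sides}
Consider a sequence of radial pieces of solutions $O(\bg)$, with $\mu\to0$, all following the same
arc and with fixed signs of $\chi_{\rm dep}$ and $\chi_{\rm arr}$. Let $\nu$ be the value of
$|\mathbf y|$ on the apocenter section. Along a subsequence, $\mathbf y/\nu$ converges on compact
subsets of the open arc to a nontrivial transverse variation, which satisfies
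\[
\chi_{\rm dep}\,\vartheta_{\rm dep}\le0,\qquad \chi_{\rm arr}\,\vartheta_{\rm arr}\ge0 .
\]
\end{lemma}

\begin{proof}
The solution is not collinear, so $\nu>0$. The convergence follows from \eqref{eq:transverse}.

Consider the forward half of the first passage. Let $\lambda=\arg(x/Z)$, with the branch which is
near zero at its end. By \eqref{eq:x} and \eqref{eq:level},
\[
\dot\lambda=g\Big(\frac1{|x|^2}+\frac{(1+\mu)\alpha\beta}{|Z|^2}\Big),\qquad
|\dot g|=|x\times T|\le C|x|^2|\lambda| .
\]
By part 2 of Lemma \ref{lem:encounter}, $|d\lambda/d\varsigma|\le C\varsigma^{-3}|g|$ and
$|dg/d\varsigma|\le C\varsigma^5|\lambda|$. Fix a small $\sigma$, and let $m$ be the maximum of
$|g|$ on $[\sqrt\mu,\sigma]$. Integrating from $\sigma$, we obtain on this interval
\[
|\lambda(\varsigma)|\le|\lambda(\sigma)|+Cm\varsigma^{-2},\qquad
|g(\varsigma)-g(\sigma)|\le C\big(\sigma^6|\lambda(\sigma)|+\sigma^4m\big).
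\]
For small $\sigma$ the second inequality gives $m\le2|g(\sigma)|+C\sigma^6|\lambda(\sigma)|$. Hence
\begin{equation}\label{eq:gest}
|g(\sqrt\mu)-g(\sigma)|\le C\sigma^4\big(|g(\sigma)|+\sigma^2|\lambda(\sigma)|\big),
\end{equation}
with $C$ independent of $\mu$ and $\sigma$.

The functions $g$ and $\lambda$ vanish on collinear states with $X<Y$. So $g(\sigma)/\nu$ and
$\lambda(\sigma)/\nu$ converge to their variations $\hat g(\sigma)$ and $\hat\lambda(\sigma)$. As
$\sigma\to0$, the transverse displacement of one planet relative to the other tends to
$\rho\,\vartheta_{\rm dep}$, and their relative velocity along the line tends to $u$. Therefore
$\sigma^2\hat\lambda(\sigma)$ stays bounded and $\hat g(\sigma)\to-\rho u\,\vartheta_{\rm dep}$.

Divide \eqref{eq:gest} by $\nu$, let $\mu\to0$, and then let $\sigma\to0$. We get
$g(\sqrt\mu)/\nu\to-\rho u\,\vartheta_{\rm dep}$, and \eqref{eq:gsign} gives the first inequality.
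At the other end the relative velocity is $-u$, and the same argument gives the second.
\end{proof}

\begin{lemma}\label{lem:same}
For small $\mu$, a radial piece between two clusters of sign $+$ is collision free. Its word
depends only on whether it follows $R_a$ or $R_b$.
\end{lemma}

\begin{proof}
The adjacent resonant arcs have directions in $(0,\pi)$, while a radial arc leaves with direction
$0$ and arrives with direction $\pi$. So both deflections are negative. Every limit in Lemma
\ref{lem:sides} therefore has $\vartheta_{\rm dep}\ge0\ge\vartheta_{\rm arr}$, and $\hat G\le0$ by
\eqref{eq:twist}. If $\hat G=0$, then both angles vanish and the variation is trivial. Hence
$\hat G<0$ for every such limit.

It follows that for small $\mu$ we have $G<0$ along the whole segment, for every itinerary. So
there is no collision, and by \eqref{eq:G} the vector $X$ turns counterclockwise. In the
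regularized coordinates the segment is close to the arc. Thus $\zeta$ stays in $\{|\zeta|>1\}$,
and its argument changes by $-2\pi j+o(1)$ on $R_a$ and by $-2\pi(j+6)+o(1)$ on $R_b$. Every
cluster begins and ends with the index $K$. So part 3 of Lemma \ref{lem:encounter} fixes the
homotopy classes of the two passages as well.
\end{proof}

Pieces of sign $-$ are time reversals of pieces of sign $+$, by Corollary \ref{cor:shadow}. They
are collision free and have the inverse words.

\subsection{Brake orbits}

For $i=0,1,2$ define the block
\[
B_i=(\text{cluster of type $i$ at }v,\ R_b,\ \text{cluster of type $0$ at }\bar v),
\]
with both clusters of sign $+$. Let $\bar B_i$ be its time reversal, which also runs from $v$ to
$\bar v$. Consider the two itineraries
\begin{equation}\label{eq:brake}
\dots B_0R_aB_0\,\underline{R_a}\,\bar B_0R_a\bar B_0\dots,\qquad
\dots \bar B_0R_a\bar B_0\,\underline{R_a}\,B_0R_aB_0\dots,
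\end{equation}
in which the sign changes only at the underlined arc.

\begin{lemma}\label{lem:brake}
For each small $\mu$ there is an integer $n$ with the following property. If $\bg$ agrees with one
of the itineraries \eqref{eq:brake} for $n$ blocks on each side of the underlined arc, then the
corresponding radial piece of $O(\bg)$ is collision free and has the trivial word.
\end{lemma}

\begin{proof}
First let $\bg$ be one of the itineraries \eqref{eq:brake}. It equals its own reversal. By
uniqueness, the point of $O(\bg)$ on the central section is fixed by time reversal, so all
velocities vanish there. Let this happen at $t=0$. Then $q_i(-t)=q_i(t)$ and $G(0)=0$.

We claim that the central segment is collision free for small $\mu$. Every limit in Lemma
\ref{lem:sides} has $\hat G=0$, so $\vartheta$ is a nonzero constant by \eqref{eq:vartheta}. In the
frame $Y>0$ we have $Y\times X=2Y\re\xi\im\xi$. Dividing the second equation in \eqref{eq:G} by
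$\mu\nu$ and integrating, we find that
\[
\frac{G(t)}{\mu\nu}\ \longrightarrow\
-\alpha\vartheta\int_0^tXY\Big(\frac1{(Y-X)^3}-\frac1{Y^3}\Big)dt
\]
uniformly on the segment, where the integral is taken along $R_a$. The integrand is positive
except at finitely many instants. So for small $\mu$, the function $G$ can vanish only near $t=0$.
There $X\ne0$, which proves the claim.

The central piece is thus collision free and retraces itself, so its word is trivial. Now fix
$\mu$. These two properties persist under small perturbations of the piece, and the lemma follows
from the continuity statement in Corollary \ref{cor:shadow}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We have kept $\alpha$ fixed in order to simplify the notation. The equations and the initial
condition \eqref{eq:initial} are smooth in $\alpha$. If we use the arcs constructed for
$\alpha_0$, then every limit $\mu\to0$ in Sections \ref{sec:setup}--\ref{sec:words} can be replaced
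by $(\mu,\alpha)\to(0,\alpha_0)$. So there is $\mu_0>0$ such that Corollary \ref{cor:shadow} and
Lemmas \ref{lem:cluster}, \ref{lem:same} and \ref{lem:brake} hold for $0<\mu<\mu_0$ and
$|\alpha-\alpha_0|<\mu_0$. Fix such masses, and take $n$ from Lemma \ref{lem:brake}.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For $i=0,1,2$ let
\[
L_i=(B_0R_a)^n\,B_i\,(R_aB_0)^n,
\]
and let $\bar L_i$ be its time reversal. By Lemmas \ref{lem:resonant}, \ref{lem:cluster} and
\ref{lem:same}, wherever $L_i$ occurs in an itinerary the corresponding part of the solution is
collision free and has the word $W u_iW'$. Here $W$ and $W'$ depend neither on $i$ nor on the rest
of the itinerary. The word $W$ belongs to $\Gamma$, because it joins the starting points of two
resonant arcs of sign $+$. The word of $\bar L_i$ is $(Wu_iW')^{-1}$.

Consider any bi-infinite concatenation of the strings
\[
S_{il}=L_i\,R_a\,\bar L_l\,R_a,\qquad i,l\in\{0,1,2\}.
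\]
It belongs to $\Sigma$, and Lemma \ref{lem:brake} applies at every change of sign. The solution is
therefore collision free. Each $S_{il}$ begins in the upper half plane and contributes the word
\[
W\,u_iu_l^{-1}\,W^{-1}.
\]
Since $c_K=(\one\two)^K\one$ and $c_k\two=(\one\two)^{k+1}$, we have for $i=1,2$
\[
h_i:=u_iu_0^{-1}=(\one\two)^K(\one\three)(\one\two)^{K+i+1}.
\]
Thus $h_1^{-1}h_2=\one\two$. So the group generated by $h_1$ and $h_2$ contains $\one\two$, hence
also $\one\three$, and it equals $\Gamma$. The strings $S_{i0}$, $S_{0i}$ and $S_{00}$ supply
$h_i$, $h_i^{-1}$ and the identity, each conjugated by $W$. Consequently every element of $\Gamma$
is the word of a finite nonempty concatenation of the strings $S_{il}$.

Choose such a concatenation for each $g_k$, and join them in order. The resulting solution has the
required words. It stays close to finitely many arcs, so its mutual distances are bounded and each
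segment lasts a time bounded below. In particular $t_k\to\pm\infty$. Scaling gives any other
negative energy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
A reduced free homotopy class is the conjugacy class of some $g\in\Gamma$. Choose a concatenation
of the strings $S_{il}$ with word $g$. Append to it one string $S_{00}$ built with an exponent
$n'>n$ in place of $n$. Lemma \ref{lem:brake} still applies at every change of sign, and the word
is still $g$. Repeat the result periodically. By Corollary \ref{cor:shadow} we obtain a collision
free reduced periodic solution in the given class, with zero angular momentum.

The solution determines its itinerary up to a shift, because it shadows the corresponding chain of
arcs. The longest run of clusters of one sign in this itinerary determines $n'$. Different values
of $n'$ therefore give geometrically distinct solutions.
\end{proof}

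\appendix

\section{Proof of Lemma \ref{lem:encounter}}\label{app:encounter}

By time reversal it suffices to study the forward half. Put $p=(Z,\dot Z,h)$ and use the time $s$
with $ds=\kappa\,d\tau$, so that $\varsigma=\sqrt\mu\,e^s$. Since $T=O(|z|^2)$, Equation
\eqref{eq:LC} gives
\[
\frac{da}{ds}=-a+O_5,\qquad \frac{db}{ds}=b+O_5,\qquad \frac{dp}{ds}=O_2 .
\]
Here $O_k$ denotes a smooth function of $(a,b,p,\mu)$ which vanishes to order $k$ at $a=b=0$. Write
$a=\varsigma A$ and $b=\varsigma B$. With the initial condition \eqref{eq:initial}, the equations
become
\begin{equation}\label{eq:volterra}
\begin{aligned}
A(\varsigma)&=\frac{\mu}{\varsigma^2}\,\hat a
+\frac1{\varsigma^2}\int_{\sqrt\mu}^{\varsigma}\sigma^5F_1\,d\sigma,\\
B(\varsigma)&=\hat b+\int_{\sqrt\mu}^{\varsigma}\sigma^3F_2\,d\sigma,\\
p(\varsigma)&=p_0+\int_{\sqrt\mu}^{\varsigma}\sigma F_3\,d\sigma .
\end{aligned}
\end{equation}
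The $F_i$ are smooth functions of $(\sigma,A,B,p,\mu)$, and $\hat a$, $\hat b$, $p_0$ are smooth in
$(\theta,\mu)$.

The system \eqref{eq:volterra} also makes sense for $\mu=0$. We have $\mu/\varsigma^2\le1$, and
each of the three kernels is at most $\sigma$. So for small $\sigma_1$ the right side is a
contraction in the supremum norm, uniformly in $\theta$ and in $\mu\ge0$. Its fixed point is smooth
in $\theta$, has uniformly bounded $\theta$-derivatives, and satisfies
\begin{equation}\label{eq:asym}
A=\frac{\mu}{\varsigma^2}\hat a+O(\varsigma^4),\qquad B=\hat b+O(\varsigma^4),\qquad
p=p_0+O(\varsigma^2).
\end{equation}

\emph{Part 1.} For $\mu=0$, the first integral in \eqref{eq:LC} tends to zero as
$\varsigma\to0$, so it vanishes identically. The fixed point is therefore a motion of the limit
problem. As $\varsigma\to0$ we have $x\to0$, $(Z,\dot Z)\to(\rho,w)$ and
$\dot x=2z'/\bar z\to ue^{i\varphi^+}$. So it is the motion named in the lemma.

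Let $D(\varsigma)$ be the distance between the fixed points for $\mu$ and for $0$. Subtracting the
two systems gives
\[
D(\varsigma)\le\frac{C\mu}{\varsigma^2}+C\int_{\sqrt\mu}^\varsigma\sigma D(\sigma)\,d\sigma .
\]
Gronwall's inequality yields $D=O(\mu/\varsigma^2+\mu|\log\mu|)$. The $\theta$-derivatives satisfy
linear systems with the same kernels, whose coefficients differ by $O(D+\mu)$. The same estimate
therefore holds for them. At fixed $\varsigma=\sigma$ the physical state is a smooth function of
$(A,B,p)$, and part 1 follows.

\emph{Parts 2 and 3.} By \eqref{eq:asym},
\[
z/\varsigma=\hat b+\frac{\mu}{\varsigma^2}\hat a+O(\varsigma^4).
\]
The vectors $\hat a$ and $\hat b$ have equal length and make the angle $|\Theta|/2<\pi$. So the
segment from $\hat b+\hat a$ to $\hat b$ stays away from the origin. Hence $|z|/\varsigma$ is
bounded above and below, and part 2 follows from $dt=|z|^2d\varsigma/(\kappa\varsigma)$.

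Along that segment the argument changes by $\Theta/4$. So on the forward half $\arg x=2\arg z$ goes
from $\varphi^+-\Theta/2$ to $\varphi^++O(\sigma_1^4+\mu/\sigma_1^2)$. The backward half accounts
for the other $\Theta/2$. The estimate for $Z$ is contained in \eqref{eq:asym}. \qed

\end{document}
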